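# The Hurwitz zeta function with irrational parameter: fourth moment, Gaussian law and zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with a power saving, for the fourth moment of $\zeta(\frac12+it,\alpha)$ for every irrational $\alpha$ that is not a Liouville number. We deduce that for almost every $\alpha$ the values $\zeta(\frac12+it,\alpha)/\sqrt{\log t}$ are asymptotically complex Gaussian. This settles the fourth-moment case of a conjecture of Heap and Sahay, and their distribution conjecture. For almost every $\alpha$ we also find the horizontal distribution of the zeros. In particular, zero percent of them lie on the critical line.

## 1. Introduction

Let $0<\alpha<1$, let $\zeta(s,\alpha)=\sum_{n\ge0}(n+\alpha)^{-s}$, and put
$$I_k(T)=\int_T^{2T}|\zeta(\tfrac12+it,\alpha)|^{2k}\,dt .$$

### Previous results

Rane [R] evaluated $I_1(T)$ for every $\alpha$. For rational $\alpha$, Sahay [S] proved $I_2(T)\sim c_\alpha T(\log T)^4$ with $c_\alpha>0$. For irrational $\alpha$ the best known result is due to Heap and Sahay [HS]: if the irrationality exponent satisfies $\mu(\alpha)<3$, then
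$$I_k(T)\asymp T(\log T)^k\qquad(0\le k\le2).$$
An asymptotic formula for $k=2$ was known only on average over $\alpha$ (Andersson; see [HS]). Heap and Sahay asked whether the condition $\mu(\alpha)<3$ is needed, and made two conjectures.

* **Conjecture 1.** $I_k(T)\sim k!\,T(\log T)^k$ for algebraic irrational $\alpha$ of degree at least $k$, and for transcendental $\alpha$ with $\mu(\alpha)=2$.
* **Conjecture 2.** For almost every $\alpha$, the values $\zeta(\frac12+it,\alpha)/\sqrt{\log T}$, $t\in[T,2T]$, are asymptotically complex Gaussian.

Gonek [G] showed for six rational values of $\alpha$ that a positive proportion of the zeros lie off the critical line. We know of no comparable result for irrational $\alpha$.

### New results

Write $e(y)=e^{2\pi iy}$, and let $\|y\|$ be the distance from $y$ to $\mathbb Z$. For $0<\kappa\le1$ consider the condition
$$\|q\alpha\|\gg q^{-1/\kappa}\qquad(q=1,2,\dots).\tag{D}$$
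Every irrational non-Liouville $\alpha$ satisfies (D), with any $\kappa<1/(\mu(\alpha)-1)$.

Fix a smooth function $V:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $d(n)$ be the divisor function, and let $d_\alpha(n)=\sum_{ab=n}e(\alpha(a+b))$.

**Theorem 1.** *If $\alpha$ satisfies (D), then*
$$\int_0^T|\zeta(\tfrac12+it,\alpha)|^4dt=\int_0^T\Big\{2\Big(\log\frac t{2\pi}+\gamma-\frac{\Gamma'}{\Gamma}(\alpha)\Big)^2+C(\alpha)\Big\}dt+O_{\alpha,\kappa}\big(T^{1-\kappa^2/100}\big),$$
*where $\gamma$ is Euler's constant and*
$$C(\alpha)=-\zeta(2,\alpha)+\lim_{X\to\infty}\sum_{n\ge1}\frac{|d_\alpha(n)|^2-2d(n)}n\,V(n/X).$$

In particular $I_2(T)\sim2T(\log T)^2$. This proves Conjecture 1 for $k=2$, and requires only $\mu(\alpha)<\infty$.

Some Diophantine condition is necessary. For each $n$, the set of $\alpha$ with $I_2(T)>T(\log T)^3$ for some $T>n$ is open, and it is dense by [S]. By Baire's theorem, some irrational $\alpha$ lies in all of these sets.

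Next, let $\mathcal W$ be a complex Brownian motion with $\mathbf E|\mathcal W(1)|^2=1$. Choose $t$ uniformly in $[T,2T]$ and put
$$F_T(z)=\frac{\zeta(\frac12+it+\frac z{\log T},\alpha)}{\sqrt{\log T}},\qquad F(z)=\int_0^1e^{-zu}\,d\mathcal W(u).$$

**Theorem 2.** *For almost every $\alpha$, the random function $F_T$ converges in law to $F$, in the space of holomorphic functions on any fixed open disc. In particular, for every Borel set $S\subset\mathbb C$ whose boundary has measure zero,*
$$\frac1T\operatorname{meas}\Big\{t\in[T,2T]:\frac{\zeta(\frac12+it,\alpha)}{\sqrt{\log T}}\in S\Big\}\longrightarrow\frac1\pi\iint_Se^{-x^2-y^2}dx\,dy .$$
*Moreover $I_k(T)\sim\Gamma(k+1)T(\log T)^k$ for all real $0\le k\le2$.*

This proves Conjecture 2. The variance here is the one dictated by Conjecture 1; the density displayed in the arXiv version of [HS] corresponds to dividing by $\sqrt{\frac12\log T}$.

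**Theorem 3.** *For almost every $\alpha$ the following holds. For every interval $J\subset\mathbb R$, the proportion of the zeros $\rho$ of $\zeta(s,\alpha)$ with $T<\Im\rho\le2T$ that satisfy $(\Re\rho-\frac12)\log T\in J$ tends to*
$$\int_Jp(y)\,dy,\qquad p(y)=\frac12\Big(\frac1{y^2}-\frac1{\sinh^2y}\Big).$$
*The proportion on the critical line tends to $0$, and the proportion of simple zeros tends to $1$.*

We do not prove Conjecture 1 for $k\ge3$, and the proofs of Theorems 2 and 3 do not identify an explicit admissible $\alpha$.

### Method

The proof of Theorem 1 opens with the same reduction as Topacogullari's evaluation [T] of the fourth moment of an individual Dirichlet $L$-function. One first moves blocks of terms across the functional equation, so that no cross term containing the root number has to be evaluated. What remains is a shifted convolution of a twisted divisor function. Our key step is to take the twist out of the resulting exponential sums, so that it appears as a weight on the *modulus* of classical Kloosterman sums.

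In [T], following Blomer and Milićević [BM], a similar effect is obtained by expanding in Dirichlet characters. The twist in $d_\alpha$ is not periodic, and we use the identity
$$m_1m_2-m_3m_4=c\,m_2-(m_3-m_2)(m_4-m_2),\qquad c=m_1+m_2-m_3-m_4.\tag{1}$$
It turns the argument $c$ of the twist into the modulus. Weil's bound, used as in Heath-Brown [HB], then takes the place of the Kuznetsov formula, and the weight $e(\alpha c)$ cancels the usual off-diagonal main term.

The outcome is a Gaussian formula for the mixed fourth moments of blocks of $\zeta(s,\alpha)$. It supplies the hypotheses of a martingale argument modelled on McLeish [M], which gives Theorem 2.

**Notation.** We put $L=\log T$ and $\tau=t/2\pi$. Sums over $x,x_i$ run through $\alpha+\mathbb Z_{\ge0}$, and sums over $m,m_i$ through the positive integers. The numbers $\varepsilon>0$ and $A>0$ are arbitrarily small and arbitrarily large, respectively, and may change from line to line. A quantity is *negligible* if it is $O(T^{-A})$, or $O(P^{-A})$ in Section 2. In Sections 2–4 we assume (D), and constants may depend on $\alpha$ and $\kappa$.

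## 2. A twisted shifted convolution

We use two elementary estimates. By (D), distinct integers $q$ with $\|q\alpha\|\le\eta$ differ by $\gg\eta^{-\kappa}$. Since $q=0$ is one of them,
$$\#\{0<|q|\le Q:\|q\alpha\|\le\eta\}\ll Q\eta^\kappa\qquad(Q,\eta>0).\tag{2}$$
Second, suppose that $\phi$ is supported on an interval of length $O(K)$, with $K\gg1$, and that $\phi^{(j)}\ll_j(U/K)^j$ for $j\ge0$. Repeated summation by parts gives
$$\sum_k\phi(k)e(\theta k)\ll K(1+K\|\theta\|/U)^{-A}.\tag{3}$$

Call $\mathbf m=(m_1,\dots,m_4)$ *proper* if $\{m_1,m_2\}\cap\{m_3,m_4\}=\emptyset$. A star on a sum restricts it to proper quadruples. We write $c(\mathbf m)=m_1+m_2-m_3-m_4$.

**Proposition 4.** *Let $M_1,\dots,M_4\gg1$, let $P=M_1M_2\asymp M_3M_4$, and let $U\ge1$. Let $W$ be a smooth function on $(0,\infty)^4$, supported where $m_i\asymp M_i$, with $\partial^{\mathbf j}W\ll_{\mathbf j}\prod_i(U/M_i)^{j_i}$ for all $\mathbf j$. Then, uniformly in $h\in\mathbb Z$,*
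$$D_h:=\sum^{*}_{m_1m_2-m_3m_4=h}e(\pm\alpha c(\mathbf m))\,W(\mathbf m)\ll U^2P^{1-\kappa/10+\varepsilon}.$$

*Proof.* By conjugation we may take the plus sign. The trivial bound is $P^{1+\varepsilon}$, so we may assume that $P$ is large, $U\le P$ and $|h|\ll P$.

**The case $h=0$.** The solutions are uniquely of the form $\mathbf m=(kb,ga,ka,gb)$ with $(a,b)=1$. Such a solution is proper exactly when $k\ne g$ and $a\ne b$. By Möbius inversion,
$$D_0=\sum_\ell\mu(\ell)\sum_{k\ne g,\ a\ne b}e\big(\alpha\ell(k-g)(b-a)\big)\,W(\ell kb,\ell ga,\ell ka,\ell gb).$$
The terms $\ell>P^{1/4}$ contribute $O(P^{3/4+\varepsilon})$ trivially.

For $\ell\le P^{1/4}$, use a smooth dyadic partition to localise $k\asymp K$, $g\asymp G$, $a\asymp A_1$, $b\asymp A_2$, where $KGA_1A_2\asymp P/\ell^2$. The four variables play symmetric roles, so we may assume that $K$ is the largest size. Then $K\gg P^{1/8}$. Restoring the terms $k=g$ costs $O(P^{7/8}\ell^{-2})$.

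By (3), the sum over $k$ is $O(K)$, and it is negligible unless $\|\alpha\ell(b-a)\|\le\eta:=UP^\varepsilon/K$. By (2), this holds for $O(\ell A_1A_2\eta^\kappa)$ pairs $a\ne b$. The dyadic piece therefore contributes $O(\ell^{-1}UP^{1-\kappa/8+\varepsilon})$. Summing over the pieces and over $\ell$ proves the claim.

**Reductions for $h\ne0$.** By symmetry assume $M_1=\max_iM_i$ and $M_3\ge M_4$. Then
$$M_2\ll M_4\ll P^{1/2}\ll M_3\le M_1 .$$
Suppose that $m_i=m_j$ with $i\le2<j$. The common value divides $h$ and determines the difference of the other two variables. Hence there are $O(M_1P^\varepsilon)$ solutions with $m_2=m_4$, and $O(P^{1/2+\varepsilon})$ other improper solutions.

**The case $h\ne0$, $M_1>P^{3/5}$.** Up to $O(P^{1/2+\varepsilon})$, we may sum over all solutions with $m_2\ne m_4$. Fix $m_2=ga$ and $m_4=gb$, with $(a,b)=1$ and $a\ne b$. If there are any solutions, they are
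$$(m_1,m_3)=(m_1^0+bk,\ m_3^0+ak),\qquad k\in\mathbb Z.$$
Put $K=M_1/M_4\asymp M_3/M_2$, so that $K\gg P^{1/10}$. We apply (3) with length $gK$ and $\theta=\alpha(b-a)$. The sum over $k$ is $O(gK)$, and it is negligible unless $\|\alpha(b-a)\|\le UP^\varepsilon/K$. By (2), the total is
$$\ll\sum_{g\ll M_2}gK\cdot\frac{M_2}g\cdot\frac{M_4}g\Big(\frac{UP^\varepsilon}K\Big)^\kappa\ll UP^{1-\kappa/10+\varepsilon}.$$

**The case $h\ne0$, $M_1\le P^{3/5}$.** Put $c=c(\mathbf m)$, $u=m_3-m_2$ and $v=m_4-m_2$. By (1), the equation becomes $cm_2-uv=h$. It has $O(M_2P^\varepsilon)$ solutions with $c=0$. Removing these and restoring the improper solutions, we get
$$D_h=\sum_{c\ne0}e(\alpha c)\sum_{uv\equiv-h\ (\mathrm{mod}\ c)}W_c(u,v)+O(P^{3/5+\varepsilon}),$$
where
$$W_c(u,v)=W(y+u+v+c,\ y,\ y+u,\ y+v),\qquad y=\frac{uv+h}c .$$
We use this definition for all real $u,v,c$ with $|c|\ge1$.

On the support we have $|c|\ll M_1$, $|u|\ll M_3$, $|v|\ll M_4$ and $|uv+h|\ll|c|M_2$. So the support of $W_c$ has area
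$$\ll\int_{|v|\ll M_4}\min\Big(M_3,\frac{|c|M_2}{|v|}\Big)dv\ll|c|M_2\log P.\tag{4}$$
The function $y$ is affine in $u$ with slope $v/c$, and affine in $v$ with slope $u/c$. Also $\partial_c^jy\ll M_2|c|^{-j}$. Since $M_1M_2\asymp M_3M_4$, it follows that
$$\partial_u^jW_c\ll\Big(\frac{UM_1}{|c|M_3}\Big)^j,\qquad\partial_v^jW_c\ll\Big(\frac{UM_1}{|c|M_4}\Big)^j,\qquad\partial_cW_c\ll\frac U{|c|}.\tag{5}$$

By Poisson summation, the sum over $u,v$ equals
$$\frac1{c^2}\sum_{r,s\in\mathbb Z}\mathcal K(r,s;|c|)\,\widehat{W_c}\Big(\frac r{|c|},\frac s{|c|}\Big),$$
where, for $c>0$,
$$\mathcal K(r,s;c)=\sum_{\substack{u,v\bmod c\\uv\equiv-h}}e\Big(\frac{ru+sv}c\Big)=\sum_{\ell\mid(c,h,s)}\ell\,S\Big(r,-\frac{hs}{\ell^2};\frac c\ell\Big).$$
Here $S$ is the classical Kloosterman sum, and the last equality follows on sorting by $\ell=(u,c)$. Weil's bound $|S(a,b;c)|\le d(c)(a,b,c)^{1/2}c^{1/2}$ gives
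$$|\mathcal K(r,s;c)|\le d(c)^2c^{1/2}(hr,hs,c)^{1/2}.$$

*Nonzero frequencies.* By (5), we may restrict to $|r|\le UP^\varepsilon M_1/M_3$ and $|s|\le UP^\varepsilon M_1/M_4$. This leaves $O(U^2P^\varepsilon M_1/M_2)$ pairs. By (4), each pair $(r,s)\ne(0,0)$ contributes
$$\ll P^\varepsilon M_2\sum_{1\le c\ll M_1}c^{-1/2}(hr,hs,c)^{1/2}\ll P^\varepsilon M_2M_1^{1/2}.$$
Their total is $\ll U^2M_1^{3/2}P^\varepsilon\le U^2P^{9/10+\varepsilon}$.

*The zero frequency.* We have
$$\mathcal K(0,0;c)=\sum_{\ell\mid(c,h)}\ell\,\varphi(c/\ell)=c\sum_{\ell\mid h}\ \sum_{k:\ k\ell\mid c}\frac{\mu(k)}k .$$
The contribution is therefore
$$\sum_{\ell\mid h}\sum_{k\ll M_1}\frac{\mu(k)}k\sum_{\substack{c\ne0\\k\ell\mid c}}e(\alpha c)\,\mathcal I(c),\qquad\mathcal I(c)=\frac1{|c|}\iint W_c(u,v)\,du\,dv .$$
By (4) and (5), the supremum and the total variation of $\mathcal I$ on $|c|\ge1$ are $O(UM_2P^\varepsilon)$. Put $q=k\ell$. Partial summation and (D) bound the inner sum by
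$$\ll UM_2P^\varepsilon\min(M_1/q,\ q^{1/\kappa})\le UM_2P^\varepsilon M_1^{1/(1+\kappa)}\le UP^{1-\kappa/4+\varepsilon},$$
since $M_1\ge P^{1/2}$. The sums over $\ell$ and $k$ cost a factor $P^\varepsilon$. ∎

## 3. Mixed fourth moments of blocks

Let $1\le\Omega\le T^{\kappa^2/80}$. Let $w\ge0$ be smooth and supported in $[\frac12,3]$, with $w^{(j)}\ll_j\Omega^j$ for $j\ge0$. Write
$$\mathbb E\,G=\frac1T\int G(t)\,w(t/T)\,dt .$$
If $G^{(j)}\ll_jT^{-j}$ for $j\ge0$, then integration by parts gives
$$\mathbb E[G(t)e^{i\lambda t}]\ll(1+T|\lambda|/\Omega)^{-A}.\tag{6}$$
The numbers $\log x$ with $x\ll T$ are spaced by $\gg1/T$. So the mean value theorem of Montgomery and Vaughan [MV] gives, uniformly in $\alpha\in(0,1)$,
$$\mathbb E\Big|\sum_{x\ll T}a_xx^{-it}\Big|^2\ll\sum_x|a_x|^2.\tag{7}$$

A *bump at scale $N$*, where $1\ll N\ll T$, is a smooth complex function $f$ supported in $[N/2,2N]$ with $f^{(j)}\ll_jN^{-j}$ for $j\ge0$. Put
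$$Z_f=\sum_xf(x)x^{-1/2-it},\qquad\widetilde Z_f=\sum_mf(\tau/m)\,e(-\alpha m)\,m^{-1/2+it}.$$

**Lemma 5.** *For a bump $f$ and $T/2\le t\le3T$, we have $Z_f=e^{i\pi/4+it}\tau^{-it}\widetilde Z_f+O(T^{-1/2})$.*

*Proof.* Poisson summation gives
$$Z_f=N^{1/2-it}\sum_{k\in\mathbb Z}e(-\alpha k)\int f(Nu)u^{-1/2}e^{it(\lambda_ku-\log u)}du,\qquad\lambda_k=\frac{kN}\tau .$$
If $\lambda_k\notin[\frac14,4]$, the integral is $O((T+|k|N)^{-A})$. There are $O(T/N)$ other values of $k$. For each of them, stationary phase at $u=1/\lambda_k$ gives the term $m=k$ of the stated formula, with an error $O(N^{1/2}T^{-3/2})$. ∎

Define
$$B^+(f)=\sum_x\frac{f(x)}x,\qquad B^-(f)=\sum_m\frac{f(\tau/m)}m,\qquad B^0(f)=\int_0^\infty f(y)\frac{dy}y,$$
and put $B=B^++B^--B^0$. For a bump at scale $N$ these are all $O(1)$, and Poisson summation gives
$$B^+-B^0\ll N^{-A},\qquad B^--B^0\ll(T/N)^{-A}.\tag{8}$$

Let $f_1,\dots,f_4$ be bumps at scales $N_1,\dots,N_4$. Put $M_i=T/N_i$ and $P=M_1M_2$. Abbreviate $Z_i=Z_{f_i}$, $B_{ij}=B(f_i\bar f_j)$, and similarly for $\widetilde Z$, $B^\pm$ and $B^0$. Set
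$$\mathbf f(\mathbf m)=f_1(\tau/m_1)f_2(\tau/m_2)\bar f_3(\tau/m_3)\bar f_4(\tau/m_4)$$
and
$$R_1=\sum_x\frac{(f_1f_2\bar f_3\bar f_4)(x)}{x^2},\qquad R_2=\sum_m\frac{\mathbf f(m,m,m,m)}{m^2},\qquad R_3=\sum^*_{m_1m_2=m_3m_4}\frac{e(-\alpha c(\mathbf m))\mathbf f(\mathbf m)}{m_1m_2}.$$
The sums $R_1$ and $R_2$ vanish unless all four scales are comparable. This and Proposition 4 give
$$R_1\ll(N_1N_2)^{-1/2},\qquad R_2\ll P^{-1/2},\qquad R_3\ll P^{-\kappa/10+\varepsilon}.\tag{9}$$

**Proposition 6.** *With this notation,*
$$\mathbb E[Z_1Z_2\bar Z_3\bar Z_4]=\mathbb E\big[B_{13}B_{24}+B_{14}B_{23}-R_1-R_2+R_3\big]+O\big(\Omega^3T^{-\kappa^2/20+\varepsilon}\big).$$

*Proof.* If $N_1N_2/N_3N_4\notin[\frac1{32},32]$, then the main term vanishes and the left side is negligible by (6). So assume $N_1N_2\asymp N_3N_4$. Put $\delta=\kappa/20$.

**Short products: $N_1N_2\le T^{1-\delta}$.** Expand the product as a sum over $x_1,\dots,x_4$. The terms with $\{x_1,x_2\}=\{x_3,x_4\}$ give
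$$\mathbb E[B^+_{13}B^+_{24}+B^+_{14}B^+_{23}-R_1].$$
Here every $M_i\gg T^\delta$, and $P\ge T$. By (8) and (9), this expression is the required main term up to an admissible error.

The other terms are controlled, as in [HS], by the small values of $\|c\alpha\|$. By symmetry assume $N_1=\max N_i$. Define the integers
$$c=x_1+x_2-x_3-x_4,\qquad u=x_3-x_2,\qquad v=x_4-x_2.$$
By (1) and (6), we need only consider terms with
$$|cx_2-uv|\le\eta:=\Omega T^{\varepsilon-\delta}.$$
Note that $\eta=o(1)$. If $c=0$ then $uv=0$, and the term has already been counted.

If $c\ne0$ then $\|c\alpha\|\le\eta$, so by (2) there are $O(N_1\eta^\kappa)$ choices of $c$. There are $O(N_2)$ choices of $x_2$. These choices determine the integer $uv$, which is nonzero because $|cx_2|\ge\alpha>\eta$. This leaves $O(T^\varepsilon)$ choices of $(u,v)$. Each term is $O(1/N_1N_2)$, so the total is $O(T^\varepsilon\eta^\kappa)=O(\Omega T^{-\kappa^2/20+\varepsilon})$.

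**Long products: $N_1N_2>T^{1-\delta}$.** Now $P<T^{1+\delta}$. We apply Lemma 5 to all four factors, and the unimodular factors cancel. By the lemma and trivial estimates, $Z_i$ and $\widetilde Z_i$ are $\ll\min(N_i,M_i)^{1/2}\ll T^{1/4}$. Their mean squares are $O(1)$ by (7). So, up to $O(T^{-1/4})$, the left side equals
$$\sum_{\mathbf m}\frac{e(-\alpha c(\mathbf m))}{\sqrt{m_1m_2m_3m_4}}\ \mathbb E\Big[\Big(\frac{m_1m_2}{m_3m_4}\Big)^{it}\mathbf f(\mathbf m)\Big].$$
Put $h=m_1m_2-m_3m_4$. We divide the terms into three classes.

*(a) Terms with $h=0$.* The improper ones are those with $\{m_1,m_2\}=\{m_3,m_4\}$. Hence this class gives exactly
$$\mathbb E[B^-_{13}B^-_{24}+B^-_{14}B^-_{23}-R_2+R_3].$$

*(b) Proper terms with $h\ne0$.* By (6) we may assume $|h|\le\Omega T^{\varepsilon-1}P$. For fixed $t$ and $h$, apply Proposition 4 with $U=\Omega T^\varepsilon$ and
$$W(\mathbf m)=\frac P{\sqrt{m_1m_2m_3m_4}}\Big(1+\frac h{m_3m_4}\Big)^{it}\mathbf f(\mathbf m).$$
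Summing over $h$, these terms contribute
$$\ll\Omega^3T^{\varepsilon-1}P^{1-\kappa/10}\ll\Omega^3T^{-\kappa/20+\varepsilon}.$$

*(c) Improper terms with $h\ne0$.* These form four families. In each, $m_i=m_j$ for a given pair $i\le2<j$, and the other two variables differ. A term lying in two families has three equal variables, whose common value is $\ll P^{1/2}$. Then $|\log(m_1m_2/m_3m_4)|\gg P^{-1/2}$, so the overlaps are negligible by (6).

Put $E_{ij}=B^+_{ij}-B^0_{ij}$. The family $m_2=m_4$, $m_1\ne m_3$ contributes the left side of
$$\mathbb E\Big[B^-_{24}\big(\widetilde Z_1\overline{\widetilde Z_3}-B^-_{13}\big)\Big]=\mathbb E[B^-_{24}E_{13}]+O(T^{-1/2}).\tag{10}$$
To prove (10), note that the $j$th derivative of $B_{24}^-$ in $t$ is $O(T^{-j})$. If $\max(N_1,N_3)\ge T^{1/2}$, then $m_1\ne m_3$ implies $|\log(m_1/m_3)|\gg T^{-1/2}$. Both averages in (10) are then negligible, by (6) and (8).

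Otherwise, use Lemma 5 to replace $\widetilde Z_1\overline{\widetilde Z_3}$ by $Z_1\bar Z_3$, at a cost $O(T^{-1/2})$. By (6) only the terms $x_1=x_3$ survive, and they give $B^+_{13}$. Also $B^-_{13}-B^0_{13}$ is negligible by (8). This proves (10). The other three families are symmetric.

Finally,
$$B_{13}B_{24}=B^-_{13}B^-_{24}+B^-_{24}E_{13}+B^-_{13}E_{24}+E_{13}E_{24},$$
and likewise for $B_{14}B_{23}$. The term $E_{13}E_{24}\ll(N_1N_2)^{-A}$ is negligible, and $R_1\ll T^{-1/4}$ by (9). Adding (a), (b) and (c) completes the proof. ∎

## 4. Proof of Theorem 1

We recall the classical approximation
$$\zeta(s,\alpha)=\sum_{x\le X}x^{-s}+\frac{X^{1-s}}{s-1}+O(X^{-\Re s}),$$
valid for $\frac14\le\Re s\le2$ and $2\pi\le|\Im s|\le\pi X$ [KV, Ch. III]. Average it over $X\in[T,2T]$ against $-V'(X/T)/T$. For bounded $z$ and $T/2\le t\le3T$, this gives
$$\zeta(\tfrac12+it+z/L,\alpha)=\sum_xV(x/T)\,x^{-1/2-it-z/L}+O(T^{-1/2}).\tag{11}$$

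Let $f(y)=V(y/T)(1-V(2y/\alpha))$. It equals $1$ on $[\alpha,T]$ and is a sum of $O(L)$ bumps. By (11), $\zeta(\frac12+it,\alpha)=Z_f+O(T^{-1/2})$. Both sides of Proposition 6 are additive in each $f_i$, so the proposition also holds with $f_1=\dots=f_4=f$. We evaluate its main term.

Splitting at $y=T^{1/2}$ and comparing sums with integrals, we find
$$B^+(f^2)=\log T^{1/2}-\frac{\Gamma'}\Gamma(\alpha)+\int_{T^{1/2}}^\infty f(y)^2\frac{dy}y+O(T^{-1/2}),$$
$$B^-(f^2)=\log\frac\tau{T^{1/2}}+\gamma+\int_0^{T^{1/2}}f(y)^2\frac{dy}y+O(T^{-1/2}).$$
Hence $B(f^2)=\log\tau+\gamma-\frac{\Gamma'}{\Gamma}(\alpha)+O(T^{-1/2})$. Also $R_1=\zeta(2,\alpha)+O(1/T)$. Since $f(\tau/m)=1$ for $m\le\tau$, we have $R_2=\zeta(2)+O(1/T)$.

For $R_3$, apply a smooth dyadic partition in each variable to the formal series
$$\sum^*_{m_1m_2=m_3m_4}\frac{e(-\alpha c(\mathbf m))}{m_1m_2}.$$
By Proposition 4, a piece with $m_1m_2\asymp P$ is $O(P^{-\kappa/10+\varepsilon})$. So the pieces form an absolutely convergent series, with sum $\mathfrak S$, say. Inserting the weight $\mathbf f(\mathbf m)$ changes only pieces with $P\gg T$, and these still obey the same bound. Thus $R_3=\mathfrak S+O(T^{-\kappa/11})$.

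The same argument applies to the weight $V(m_1m_2/X)$. The equation $m_1m_2=m_3m_4=n$ has $2d(n)-\mathbf 1_{n=\square}$ improper solutions, each with $c(\mathbf m)=0$. Therefore
$$\mathfrak S=\lim_{X\to\infty}\sum_n\frac{|d_\alpha(n)|^2-2d(n)+\mathbf 1_{n=\square}}nV(n/X).$$
So the limit defining $C(\alpha)$ exists, and $C(\alpha)=\mathfrak S-\zeta(2)-\zeta(2,\alpha)$.

Let $\mathcal P(t)$ be the expression in braces in Theorem 1. We have shown that
$$\mathbb E|Z_f|^4=\mathbb E\,\mathcal P+O(\Omega^3T^{-\kappa^2/20+\varepsilon}).$$
In particular $\mathbb E|Z_f|^4\ll L^2$. By Hölder's inequality, the same formula holds with $\zeta(\frac12+it,\alpha)$ in place of $Z_f$.

Take $\Omega=T^{\kappa^2/80}$, and use weights $w_-\le\mathbf 1_{[1,2]}\le w_+$ with $\int(w_+-w_-)\ll1/\Omega$. This gives
$$I_2(T)=\int_T^{2T}\mathcal P(t)\,dt+O(T^{1-\kappa^2/80+\varepsilon}).$$
Summing over dyadic intervals proves the theorem. ∎

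## 5. Proof of Theorem 2

Fix a weight $w$ as in Section 3, with $\Omega=1$ and $\int w=1$. Then $\mathbb E$ is a probability average. For complex $g\in C_c^\infty(0,1)$ put
$$Y_g=Y_g(t,\alpha)=L^{-1/2}\sum_xg\Big(\frac{\log x}L\Big)x^{-1/2-it}.$$
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to $L^2(0,1)$.

The function $g(\log y/L)$ is a sum of $O(L)$ bumps, at scales between $T^\eta$ and $T^{1-\eta}$ for some $\eta>0$. By (6),
$$\mathbb E|Y_g|^2\to\|g\|_2^2.\tag{12}$$
If $\alpha$ satisfies (D) for some $\kappa$, as almost every $\alpha$ does, then Proposition 6, (8) and (9) give
$$\mathbb E[Y_{g_1}Y_{g_2}\bar Y_{g_3}\bar Y_{g_4}]\to\langle g_1,g_3\rangle\langle g_2,g_4\rangle+\langle g_1,g_4\rangle\langle g_2,g_3\rangle.\tag{13}$$

### 5.1. An approximate martingale property

Blocks with large $x$ vary slowly with $\alpha$, while blocks with small $x$ vary quickly. The next lemma exploits this. It is the only place where we average over $\alpha$.

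**Lemma 7.** *Let $0<a<b\le1$ and $r\ge0$. Let $g,g_1,\dots,g_r\in C_c^\infty(0,1)$, with $g$ supported in $(0,a]$ and each $g_i$ supported in $[b,1)$. Let $\Phi:\mathbb C^r\to\mathbb C$ be bounded and Lipschitz. Then*
$$\int_0^1\big|\mathbb E[\Phi(Y_{g_1},\dots,Y_{g_r})\,Y_g]\big|\,d\alpha\ll T^{-(b-a)/6}.$$
*The same holds with $\Re Y_g$ in place of the last factor $Y_g$.*

*Proof.* All constants in this proof are uniform in $\alpha$. Put $G_\alpha=\Phi(Y_{g_1},\dots,Y_{g_r})$ and $\eta=(b-a)/3$. By (7), we have $\mathbb E|Y_g|^2\ll1$ and
$$\mathbb E|\partial_\alpha Y_{g_i}|^2\ll T^2\sum_{x\ge T^b}x^{-3}\ll T^{2-2b}.$$
Hence $(\mathbb E|G_\alpha-G_\beta|^2)^{1/2}\ll|\alpha-\beta|T^{1-b}$.

Partition $(0,1)$ into intervals $I$ of length $\asymp T^{b-1-\eta}=T^{a-1+2\eta}$, and choose $\alpha_I\in I$. On $I$ we may replace $G_\alpha$ by $G_{\alpha_I}$, which changes the integrand by $O(T^{-\eta})$. For a suitable function $\xi(\alpha)$ of modulus one, Cauchy–Schwarz gives
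$$\int_I|\mathbb E[G_{\alpha_I}Y_g]|\,d\alpha=\mathbb E\Big[G_{\alpha_I}\int_I\xi(\alpha)Y_g\,d\alpha\Big]\ll\Big(\iint_{I^2}\big|\mathbb E[Y_g(t,\alpha)\overline{Y_g(t,\beta)}]\big|\,d\alpha\,d\beta\Big)^{1/2}.$$

Suppose that $\alpha,\beta\in I$ and $|\alpha-\beta|\ge T^{a-1+\eta}$. For positive $x\in\alpha+\mathbb Z$ and $y\in\beta+\mathbb Z$ with $x,y\le T^a$, we have
$$|\log(x/y)|\ge|\alpha-\beta|\,T^{-a}\ge T^{\eta-1}.$$
So the integrand is negligible for such pairs, by (6). The remaining pairs have measure $O(|I|^2T^{-\eta})$, and there the integrand is $O(1)$. Thus $I$ contributes $O(|I|T^{-\eta/2})$, and we sum over $I$.

The last assertion follows by applying the result to both $\Phi$ and $\bar\Phi$. ∎

Let $T_n=e^{\sqrt n}$. Then $\sum_nT_n^{-\eta}<\infty$ for every $\eta>0$. So, for almost every $\alpha$, the integrand in Lemma 7 tends to $0$ along $T=T_n$. We use this for only countably many choices of the data. Until the end of Section 5.3, $T$ runs through this sequence.

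### 5.2. The Gaussian law for $Y_g$

Let $\mathcal G\subset C_c^\infty(0,1)$ be countable and dense in $L^2(0,1)$. We claim that for almost every $\alpha$ and every $g\in\mathcal G$,
$$\mathbb E\,e^{i\Re Y_g}\to e^{-\|g\|_2^2/4}.\tag{14}$$

Fix $g$ and an integer $J\ge2$. For $1\le j\le J$, choose a smooth function $0\le\phi_j\le1$ that is compactly supported in $(1-\frac jJ,1-\frac{j-1}J)$ and equals $1$ there outside a set of measure $J^{-2}$. Put
$$Y_j=Y_{g\phi_j},\qquad X_j=\Re Y_j,\qquad S_j=\sum_{i\le j}X_i,\qquad Q_j=\sum_{i\le j}X_i^2 .$$
Also put $\sigma_j=\|g\phi_j\|_2^2$ and $v=\frac12\|g\|_2^2$. Below, implied constants are independent of $J$, and $o(1)$ refers to $T\to\infty$ with $J$ fixed.

We have $\sigma_j\ll1/J$ and $\sum\sigma_j=2v+O(1/J)$. By (12),
$$\mathbb E|S_J-\Re Y_g|^2\ll J^{-1}+o(1).\tag{15}$$
The functions $g\phi_j$ have disjoint supports. So (12) and (13) give $\mathbb E|Y_j|^4\to2\sigma_j^2$, and
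$$\mathbb E\Big(\sum_j(|Y_j|^2-\sigma_j)\Big)^2\to\sum_j\sigma_j^2,\qquad\mathbb E\Big|\sum_jY_j^2\Big|^2\to2\sum_j\sigma_j^2 .$$
Since $2X_j^2=|Y_j|^2+\Re Y_j^2$, it follows that
$$\mathbb E(Q_J-v)^2\ll J^{-1}+o(1),\qquad\sum_j\mathbb E|X_j|^3\ll J^{-1/2}+o(1).\tag{16}$$

Fix $\theta\in C_c^\infty(\mathbb R)$ with $\theta(q)=e^{q/2}$ on $[0,v+1]$, and let $H(s,q)=e^{is}\theta(q)$. Uniformly for real $s,q,X$,
$$H(s+X,q+X^2)-H(s,q)=iH(s,q)X+e^{is}\big(\theta'(q)-\tfrac12\theta(q)\big)X^2+O(|X|^3).$$
This is Taylor's formula for $|X|\le1$, and it is trivial for $|X|>1$. Apply it with $(s,q,X)=(S_{j-1},Q_{j-1},X_j)$, sum over $j$, and take averages. The three kinds of terms behave as follows.

* The quantity $H(S_{j-1},Q_{j-1})$ is a bounded Lipschitz function of $Y_1,\dots,Y_{j-1}$. The supports of $\phi_1,\dots,\phi_{j-1}$ lie strictly to the right of that of $\phi_j$. By Lemma 7, the linear terms are $o(1)$ for almost every $\alpha$.
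* The quadratic terms all vanish unless $Q_J>v+1$. Their sum is therefore $\ll Q_J\mathbf 1_{Q_J>v+1}\ll(Q_J-v)^2$, which is controlled by (16).
* The cubic terms are controlled by (16).

Since $H(0,0)=1$, we obtain
$$\mathbb E[e^{iS_J}\theta(Q_J)]=1+O(J^{-1/2})+o(1).$$
Now $\theta(Q_J)=e^{v/2}+O(|Q_J-v|)$. So (15) and (16) give
$$\mathbb E\,e^{i\Re Y_g}=e^{-v/2}+O(J^{-1/2})+o(1).$$
Letting $J\to\infty$ proves (14).

### 5.3. Convergence of $F_T$

Fix $\alpha$ for which (14) holds for all $g\in\mathcal G$. Given finitely many $c_k,z_k\in\mathbb C$, put $g_0(u)=\sum_kc_ke^{-z_ku}$. By (11) and (7), for $g\in\mathcal G$,
$$\limsup_{T\to\infty}\ \mathbb E\Big|\sum_kc_kF_T(z_k)-Y_g\Big|^2\ll\|g_0-g\|_2^2 .$$
Since $\mathcal G$ is dense, (14) implies
$$\mathbb E\exp\Big(i\Re\sum_kc_kF_T(z_k)\Big)\to e^{-\|g_0\|_2^2/4}=\mathbf E\exp\Big(i\Re\sum_kc_kF(z_k)\Big).$$
So the finite-dimensional distributions converge.

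By (11) and (7), $\mathbb E|F_T(z)|^2$ is bounded on every fixed disc. By Cauchy's formula, the same holds for the average of $\sup|F_T|^2$ over every fixed disc. Montel's theorem then gives tightness. Hence $F_T\to F$ in law along $T_n$, when $t$ has density $w(t/T)/T$.

Apply this to a sequence of weights $w$ tending to $\mathbf 1_{[1,2]}$ in $L^1$. For almost every $\alpha$ we get convergence along $T_n$ with $t$ uniform in $[T_n,2T_n]$.

Now let $T_n\le T<T_{n+1}$. Since $T_{n+1}/T_n\to1$, the uniform measures on $[T,2T]$ and $[T_n,2T_n]$ differ by $o(1)$ in total variation. Also $F_T(z)=\lambda^{1/2}F_{T_n}(\lambda z)$, where $\lambda=\log T_n/\log T\to1$. So the convergence holds as $T\to\infty$ through all real values.

Finally, $F(0)=\mathcal W(1)$ has density $\pi^{-1}e^{-|z|^2}$, and $\mathbf E|F(0)|^{2k}=\Gamma(k+1)$. Theorem 1 gives the moment $k=2$, and it makes $|F_T(0)|^{2k}$ uniformly integrable for $0\le k<2$. This proves Theorem 2. ∎

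## 6. Proof of Theorem 3

We use two standard results.

1. The number of zeros of $\zeta(s,\alpha)$ with $1<\Im s\le T$, counted with multiplicity, is $\frac T{2\pi}\log\frac T{2\pi e\alpha}+O(\log T)$. See [LG, Ch. 8], together with the zero-free regions in [Sp].
2. Let $F$ be a Gaussian analytic function with $\mathbf E|F(z)|^2>0$ everywhere. Its zeros are almost surely simple, and their intensity with respect to area is $\frac1{4\pi}\Delta\log\mathbf E|F(z)|^2$. This is the Edelman–Kostlan formula; see [HKPV, §2.4].

Let $N(T)$ count the zeros with $T<\Im\rho\le2T$, so that $N(T)\sim TL/2\pi$. For our function $F$, with $y=\Re z$,
$$\mathbf E|F(z)|^2=\int_0^1e^{-2yu}du=e^{-y}\,\frac{\sinh y}y .$$
The intensity of its zeros is therefore $p(y)/2\pi$. Moreover
$$\int_{\mathbb R}p(y)\,dy=\tfrac12\big[\coth y-1/y\big]_{-\infty}^\infty=1.$$

Let $\alpha$ be as in Theorem 2, and let $J$ be a bounded open interval. For a holomorphic function $G$ on a large disc, let $\nu(G)$ be the number of its simple zeros in the open rectangle $J+i(0,1)$. By Rouché's theorem, $\nu$ is lower semicontinuous. So Theorem 2 and the portmanteau theorem give
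$$\liminf_{T\to\infty}\frac1T\int_T^{2T}\nu(F_T)\,dt\ \ge\ \mathbf E\,\nu(F)=\frac1{2\pi}\int_Jp .$$

Let $N_J(T)$ count the simple zeros with $T<\Im\rho\le2T$ and $(\Re\rho-\frac12)L\in J$. A given zero is counted by $\nu(F_T)$ for a set of $t$ of measure at most $1/L$. There are $O(L)$ zeros with $2T<\Im\rho\le2T+1$. So the average on the left is at most $(N_J(T)+O(L))/(TL)$, and
$$\liminf_{T\to\infty}\frac{N_J(T)}{N(T)}\ge\int_Jp.\tag{17}$$
By exhaustion, (17) also holds for unbounded open intervals.

Take $J=(-\infty,0)$ and $J=(0,\infty)$. Since $p$ has total mass $1$, all but $o(N(T))$ of the zeros are simple and lie off the critical line. For a general interval, (17) applied to its interior gives the required lower bound. Applied to the components of the interior of its complement, it gives the matching upper bound. ∎

## References

[BM] V. Blomer and D. Milićević, *Kloosterman sums in residue classes*, J. Eur. Math. Soc. 17 (2015).

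[G] S. M. Gonek, *The zeros of Hurwitz's zeta-function on $\sigma=1/2$*, in Analytic Number Theory, Lecture Notes in Math. 899, Springer, 1981.

[HB] D. R. Heath-Brown, *The fourth power moment of the Riemann zeta function*, Proc. London Math. Soc. (3) 38 (1979).

[HKPV] J. B. Hough, M. Krishnapur, Y. Peres and B. Virág, *Zeros of Gaussian Analytic Functions and Determinantal Point Processes*, Amer. Math. Soc., 2009.

[HS] W. Heap and A. Sahay, *The fourth moment of the Hurwitz zeta function*, J. Reine Angew. Math. (2025); arXiv:2405.10888.

[KV] A. A. Karatsuba and S. M. Voronin, *The Riemann Zeta-Function*, de Gruyter, 1992.

[LG] A. Laurinčikas and R. Garunkštis, *The Lerch Zeta-function*, Kluwer, 2002.

[M] D. L. McLeish, *Dependent central limit theorems and invariance principles*, Ann. Probab. 2 (1974).

[MV] H. L. Montgomery and R. C. Vaughan, *Hilbert's inequality*, J. London Math. Soc. (2) 8 (1974).

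[R] V. V. Rane, *On the mean square value of Dirichlet L-series*, J. London Math. Soc. (2) 21 (1980).

[S] A. Sahay, *Moments of the Hurwitz zeta function on the critical line*, Math. Proc. Cambridge Philos. Soc. 174 (2023); arXiv:2103.13542.

[Sp] R. Spira, *Zeros of Hurwitz zeta functions*, Math. Comp. 30 (1976), 863–866.

[T] B. Topacogullari, *The fourth moment of individual Dirichlet L-functions on the critical line*, Math. Z. 298 (2021).
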